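\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\pf}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill $\Box$\par\bigskip}
\newcommand{\num}[1]{\par\medskip\noindent{\bf #1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\End}{\operatorname{End}}

\begin{document}

\title{Subvarieties meeting every isogeny class\\ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over the algebraic closure of a finite field, we construct subvarieties
of the powers of a Siegel modular variety which meet every isogeny class
and have asymptotically half the ambient dimension.
We also find a hypersurface meeting every isogeny class
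in any product of four Siegel modular varieties of genus at least two,
and in the sixth power of the $j$-line.
For these varieties, the question of Chai and Oort
therefore has a negative answer in every positive characteristic.
\end{abstract}

\begin{center}
{\large 0. Introduction}
\end{center}

Let $\cS=\cA_{g_1}\times\cdots\times\cA_{g_m}$ be a product of moduli spaces
of principally polarized abelian varieties, let $M$ be its dimension,
and let $X$ be a closed subvariety different from $\cS$.
Is there a point of $\cS$ that is isogenous to no point of $X$?
For $\cS=\cA_g$ this is the question of Chai and Oort (\cite{CO}),
which contains Katz's question on abelian varieties isogenous to no Jacobian.
Over $\bar{\QQ}$ such a point of $\cA_g$ exists
(\cite{CO}, \cite{Ts}, \cite{MZ}).
Over $\bar{\FF}_p$, Shankar and Tsimerman (\cite{ST}) expect the opposite
when $X$ is large.
An ordinary isogeny class has about $q^{M/2}$ points over $\FF_q$,
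so their heuristic puts the threshold at $\dim X=M/2$.
Using sum-product estimates, they construct a hypersurface in $\cA_1^{270}$
that meets every isogeny class.
We know of no earlier example in which all $g_i\geq 2$,
and of none whose dimension is near the predicted threshold.

Here we reach this threshold asymptotically, for every genus and every $p$.
If $D$ is the largest dimension of a factor of $\cS$,
we construct a subvariety $X$ with
\[ \dim X\leq \tfrac12 M+3\sqrt{M}+2D \]
that meets every isogeny class of $\cS(\bar{\FF}_p)$, ordinary or not.
We show that a hypersurface with this property exists
as soon as four of the $g_i$ are at least $2$ (Theorem 4.4).
For $\cS=\cA_1^n$ we obtain the sharper bound $\lceil n/2\rceil+2$,
and in particular we replace $270$ by $6$ (Theorem 4.1).
The equations are simple in this case:
any $2t$ ordinary elliptic curves can be moved by isogenies so that the points
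$(j_1,j_2),\dots,(j_{2t-1},j_{2t})$ of the plane are collinear.
We also check that, for the version of the problem on $\cA_1^n$
in which the isogenies are defined over the given finite field,
the constant $\frac12$ is best possible (Proposition 4.5).
The question for a single factor $\cA_g$ is not settled here.

The plan of treating isogeny classes simply as large subsets
of $\FF_q$-points is that of \cite{ST}.
In place of sum-product estimates we use a second moment argument,
known from universal hashing (\cite{CW}, \cite{ILL})
and from incidence geometry over finite fields (\cite{Alon}).
It shows that a large set contains a solution
of most systems of linear equations of a suitable size.
One system can then serve many sets at once,
and $X$ is obtained by eliminating its coefficients.

There are two parts.
Part I gives lower bounds for the size of isogeny classes.
In \S 1 we treat ordinary elliptic curves through their canonical lifts,
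and in \S 2 we treat simple abelian varieties with any Newton polygon.
Part II contains the constructions.
The linear systems are studied in \S 3, and the theorems are proved in \S 4.

\begin{center}
{\bf Notations}
\end{center}

\noindent
$p$, a prime number; $q$ and $q_0$, powers of $p$\\
$\FF$, an algebraic closure of $\FF_p$\\
$\cA_g$, the coarse moduli space over $\FF_p$ of principally polarized
abelian varieties of dimension $g$;
we identify $\cA_1$ with $\Aff^1$ by the $j$-invariant\\
$|\cdot|_\ell$, the $\ell$-adic absolute value with $|\ell|_\ell=\ell^{-1}$

\medskip
Subvarieties are closed and may be reducible.
Two points of $\cS(\FF)$ are {\em isogenous} if, for each $i$,
the abelian varieties underlying their $i$-th coordinates
are isogenous over $\FF$.
As in the question on Jacobians,
isogenies are not required to respect polarizations.

\begin{center}
{\large {\bf I. The size of isogeny classes}}
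\end{center}

\begin{center}
{\large 1. Ordinary elliptic curves}
\end{center}

\num{1.1.}
Let $E$ be an ordinary elliptic curve over $\FF_{q_0}$ with Frobenius $\pi$.
Let $d_K$, $h_K$ and $\chi$ be the discriminant, the class number
and the quadratic character of the imaginary quadratic field $K=\QQ(\pi)$.
Write $\pi=\sqrt{q_0}\,e^{i\theta}$.
The number $e^{2i\theta}=\pi/\bar\pi$ is not a unit at $p$,
so it is not a root of unity.
For $k\geq1$ put $q=q_0^k$.
The conductor of the order $\ZZ[\pi^k]$ is
\begin{equation*}
f_k=2\sqrt{q}\,|\sin k\theta|\,/\sqrt{|d_K|}.
\tag{1.1.1}
\end{equation*}

The Frobenius of an ordinary elliptic curve acts on the first homology group
of its canonical lift.
By Deligne's theorem (\cite{Del}), this gives an equivalence between
the elliptic curves over $\FF_q$ that are $\FF_q$-isogenous to $E$
and the lattices in $K$ that are stable under $\pi^k$.
The morphisms between two lattices do not change
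when $k$ is replaced by a multiple.
Hence lattices that are not homothetic give distinct $j$-invariants.
We write $N(E,q)$ for the number of $j$-invariants obtained in this way.

\num{Lemma 1.2.}
{\em We have
\[ N(E,q)\geq \frac{h_Kf_k}{3}
   \prod_{\ell\mid f_k}\Big(1+\frac{1-\chi(\ell)}{\ell}\Big). \]}

\pf
The number $N(E,q)$ is the sum of the class numbers of the orders of $K$
whose conductor $f$ divides $f_k$.
The order of conductor $f$ has class number at least
$\frac13h_Kf\prod_{\ell\mid f}(1-\chi(\ell)/\ell)$.
The sum of $f\prod_{\ell\mid f}(1-\chi(\ell)/\ell)$ over $f\mid f_k$
is multiplicative in $f_k$.
Its value at $\ell^a$, for $a\geq1$, is
\[ 1+(\ell-\chi(\ell))\frac{\ell^a-1}{\ell-1}
  =\ell^a+(1-\chi(\ell))\frac{\ell^a-1}{\ell-1}
  \geq \ell^a\Big(1+\frac{1-\chi(\ell)}{\ell}\Big). \]
\qed

\num{Proposition 1.3.}
{\em Let $E_1,\dots,E_n$ be ordinary elliptic curves over $\FF_{q_0}$
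and let $C>0$.
There are infinitely many powers $q$ of $q_0$ such that
$N(E_i,q)\geq C\sqrt q$ for all $i$.}

\medskip
\pf
We index the objects of \S 1.1 by $i$.
Fix a real number $y$, and let $k_0$ be a common multiple
of the numbers $\ell+1$ for the primes $\ell\leq y$.
If $\ell\leq y$ is inert in $K_i$,
then $\pi_i^{\ell+1}$ is congruent to a rational integer modulo $\ell$.
So $\ell$ divides the conductor of $\ZZ[\pi_i^k]$
for every multiple $k$ of $k_0$.

As $k$ runs through the multiples of $k_0$,
the numbers $(\pi_i/\bar\pi_i)^k$ are equidistributed on the unit circle.
The $k$ with $|\sin k\theta_i|<1/(2n)$ therefore have density at most $1/(2n)$
among these multiples.
Thus infinitely many multiples satisfy $|\sin k\theta_i|\geq1/(2n)$ for all $i$.
Every factor of the product in Lemma 1.2 is at least $1$.
For these $k$, formula (1.1.1) therefore gives
\[ N(E_i,q)\geq\frac{\sqrt q}{3n\sqrt{|d_{K_i}|}}
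   \prod_{\ell\leq y,\ \chi_i(\ell)=-1}\Big(1+\frac2\ell\Big). \]
By Dirichlet's theorem the product tends to infinity with $y$.
It remains to choose $y$ large enough.
\qed

\begin{center}
{\large 2. Simple abelian varieties}
\end{center}

\num{2.1.}
Let $\xi$ be the Newton polygon of an abelian variety of dimension $g$
over $\FF$, with slopes $s_1,\dots,s_{2g}\in[0,1]$.
Fix once and for all a principally polarized abelian variety over $\FF$
with this Newton polygon,
and let $(G_\xi,\lambda_\xi)$ be its polarized $p$-divisible group.
The {\em central leaf} $Z_\xi\subset\cA_g\otimes\FF$ consists of the points
whose polarized $p$-divisible group is geometrically isomorphic to
$(G_\xi,\lambda_\xi)$.
We use two facts.

i) The set $Z_\xi$ is locally closed (\cite{O1}, \S 3), and its dimension is
\[ c(\xi)=\sum_{1\leq i\leq j\leq 2g}\max(0,\,1-s_i-s_j) \]
(\cite{O2}; this is the number $\langle 2\rho,\nu\rangle$ of \cite{Ham}).
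For the ordinary polygon, $Z_\xi$ is the ordinary locus
and $c(\xi)=g(g+1)/2$.

ii) Two quasi-polarized $p$-divisible groups over $\FF$
with the same Newton polygon are related by a quasi-isogeny
that respects the quasi-polarizations (cf. \cite{O1}, \S 3).
Indeed, on the isocrystal the parts of slope $s\neq\frac12$ and $1-s$
are in duality.
The part of slope $\frac12$ corresponds to a hermitian form
over the quaternion division algebra over $\QQ_p$,
and such a form is determined by its rank.

For an abelian variety $A$ over $\FF$ with Newton polygon $\xi$,
let $S(A,q)$ be the set of points of $\cA_g(\FF_q)$
that lie on $Z_\xi$ and are isogenous to $A$.

\num{2.2.}
Suppose that $A$ is simple and not supersingular.
Choose a model over $\FF_{q_0}$ over which all endomorphisms
and a polarization $\lambda$ are defined, and let $\pi$ be its Frobenius.
By Tate's theorem (\cite{Tate}), the center $L$ of $\End(A)\otimes\QQ$
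equals $\QQ(\pi^k)$ for every $k\geq1$.
It is a CM field.
Let $L^+$ be its maximal real subfield and $\cO$ its ring of integers.
For $\ell\neq p$, the rational Tate module $V_\ell=T_\ell\otimes\QQ$ of $A$
is free of rank $d=2g/[L:\QQ]$ over $L_\ell=L\otimes\QQ_\ell$.

Fix $\iota\in L^\times$ with $\bar\iota=-\iota$.
After a choice of generator of $\ZZ_\ell(1)$,
the Weil pairing of $\lambda$ on $V_\ell$ is $\Tr(\iota h(x,y))$
for a unique hermitian form $h$.
For $b\in(L^+_\ell)^\times$ put $\psi_b=\Tr(b\iota h)$.
Fix a finite set $\mathcal K\subset(L^+)^\times$
in which every pattern of signs at the real places occurs.
Let $\Sigma$ be a finite set of primes containing $2$ and $p$,
such that for $\ell\notin\Sigma$ the following hold:
$\ell$ is unramified in $L$ and prime to $\deg\lambda$,
the lattice $T_\ell$ is stable under $\cO_\ell$,
and $\iota$ and the elements of $\mathcal K$ are units at $\ell$.

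Let $\alpha$ run through the eigenvalues different from $1$
of $q_0^{-1}\operatorname{Sym}^2(\pi)$ on $\operatorname{Sym}^2V_\ell$,
counted with multiplicity, and put
\[ \Delta_k=\prod_\alpha(1-\alpha^k)\in\ZZ[1/p]. \]
Each $\alpha$ is the quotient of two distinct conjugates of $\pi$.
It has complex absolute value $1$ and is a unit away from $p$.
It is not a root of unity, since $\QQ(\pi^k)=L$ for all $k$.

For a given $k$ we write $q=q_0^k$, $\varphi=\pi^k$ and
$R=\ZZ[\varphi,\bar\varphi]$.
For $\Lambda=\cO_\ell$ or $R_\ell$, let $U_d(\Lambda)$ be the group
of matrices $\gamma\in M_d(\Lambda)$ with ${}^t\bar\gamma\,\gamma=1$.

\num{Lemma 2.3.}
{\em There is an integer $k_0\geq1$ such that,
for every multiple $k$ of $k_0$,
\[ \#S(A,q)\geq 4^{-4g^2}\prod_{\ell\notin\Sigma}
   [U_d(\cO_\ell):U_d(R_\ell)]. \]}

\pf
Let $\beta=\varphi+\bar\varphi$ and let $P$ be its minimal polynomial.
We have $R=\ZZ[\beta]\oplus\ZZ[\beta]\varphi$.
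So the dual of $R$ for the trace form is $\delta^{-1}R$, where
$\delta=(\varphi-\bar\varphi)P'(\beta)$.
Since $\bar\delta=-\delta$, there is $\kappa\in\mathcal K$ such that
$b=\kappa/(\iota\delta)$ is a totally positive element of $L^+$.
A positive multiple of $\lambda b$ is then a polarization of $A$.
The Weil pairing of $\lambda b$ is $\psi_b=\Tr(\delta^{-1}\kappa h)$.
We now modify $A$ at each prime so that $\lambda b$ becomes principal.

Let $\ell\notin\Sigma$.
The form $\kappa h$ is unimodular on $T_\ell$ and $\cO_\ell$ is unramified,
so $T_\ell$ has a basis that is orthonormal for $\kappa h$.
Let $M_\ell$ be the $R_\ell$-span of this basis.
It is stable under $\varphi$ and self-dual for $\psi_b$.
The same is true of $\gamma M_\ell$ for every $\gamma\in U_d(\cO_\ell)$.
This gives $[U_d(\cO_\ell):U_d(R_\ell)]$ lattices,
each of which spans $T_\ell$ over $\cO_\ell$.
For almost all $\ell$ the only one is $T_\ell$.

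For $\ell\in\Sigma$, choose representatives $u$, independent of $k$,
for the finite quotient of $(L_\ell^+)^\times$ by the norms from
$L_\ell^\times$.
We can write $b=uz\bar z$ with such a $u$ and with $z\in L_\ell^\times$.

If $\ell\neq p$, fix for each $u$ a lattice $M_u\subset V_\ell$
that is self-dual for the symplectic form $\psi_u$.
We require that $\pi^{k_0}$ stabilize these finitely many lattices.
Then $z^{-1}M_u$ is stable under $\varphi$ and self-dual for $\psi_b$.

If $\ell=p$, use \S 2.1 ii) to fix for each $u$ a quasi-isogeny
$f_u:A[p^\infty]_\FF\to G_\xi$ with $f_u^*\lambda_\xi=\lambda u$.
Some multiple $p^nf_u$ is an isogeny, and its kernel is a finite group scheme.
We require that these finitely many kernels be defined over $\FF_{q_0^{k_0}}$.
Then $f_u$ is defined over $\FF_q$ for a suitable model of $G_\xi$.
So is $f_uz$, because $z\in\QQ_p[\pi]$.
We have $(f_uz)^*\lambda_\xi=\lambda b$.

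Keep these data at the primes of $\Sigma$,
and choose one of the lattices $\gamma M_\ell$ for each $\ell\notin\Sigma$.
This defines an abelian variety $A'$ over $\FF_q$
with a quasi-isogeny $A\to A'$.
On $A'$, the class $\lambda b$ is a principal polarization,
and we obtain a point of $S(A,q)$.

Suppose that two choices give the same point.
Then some $x\in(\End(A)\otimes\QQ)^\times$ preserves $\lambda b$
and the data at $\Sigma$, and carries the first choice to the second.
Since $x$ commutes with $\cO$, it preserves $T_\ell$ for $\ell\notin\Sigma$.
Let $A''$ be the abelian variety defined by these $T_\ell$
and the data at $\Sigma$.
Then $x$ is an automorphism of $A''$ that preserves $\lambda b$.
Such automorphisms form a finite group.
It acts faithfully on $A''[3]$ if $p\neq3$, and on $A''[4]$ if $p=3$.
Hence at most $4^{4g^2}$ choices give the same point.
\qed

\num{Lemma 2.4.}
{\em There is a constant $C\geq1$, depending only on $g$, such that
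for all $k$ and all $\ell\notin\Sigma$,
\[ [U_d(\cO_\ell):U_d(R_\ell)]\geq C^{-1}|\Delta_k|_\ell^{-1/2}. \]}

\pf
Let $\Lambda$ be $\cO_\ell$ or $R_\ell$.
The group $U_d(\Lambda)$ is the group of $\ZZ_\ell$-points
of a group scheme $\mathcal U_\Lambda$.
Its Lie algebra $\fu(\Lambda)$ consists of the skew-hermitian matrices,
and has rank $w=d^2[L^+:\QQ]$.
The scheme $\mathcal U_\Lambda$ is smooth because $\ell$ is odd:
if ${}^t\bar\gamma\gamma=1+\epsilon$ and the entries of $\epsilon$
lie in an ideal of square zero, then $\gamma(1-\epsilon/2)$ is unitary.

The Cayley transform $x\mapsto(1+x)(1-x)^{-1}$ is a bijection from
$\ell\fu(\Lambda)$ to the kernel of
$U_d(\Lambda)\to\mathcal U_\Lambda(\FF_\ell)$.
For $\Lambda=\cO_\ell$ it is an isometry,
so it preserves the normalized Haar measures.
Therefore
\[ [U_d(\cO_\ell):U_d(R_\ell)]=[\fu(\cO_\ell):\fu(R_\ell)]\cdot
 \frac{\#\mathcal U_{\cO_\ell}(\FF_\ell)}{\#\mathcal U_{R_\ell}(\FF_\ell)}. \]
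The numerator is the order of a product of finite general linear
and unitary groups, so it is $\gg_g\ell^w$.
The denominator counts the points of a scheme of dimension $w$
defined by quadratic equations in a bounded number of variables,
so it is $\ll_g\ell^w$.
It remains to show that
$[\fu(\cO_\ell):\fu(R_\ell)]=|\Delta_k|_\ell^{-1/2}$.

Let $\varphi_a$ be the conjugates of $\varphi$, and put
\[ P_1=\prod_a(1-\varphi_a^2/q),\qquad
   P_2=\prod_{\{a,a'\}}(1-\varphi_a\varphi_{a'}/q). \]
The second product runs over the unordered pairs with
$\varphi_{a'}\neq\varphi_a,\bar\varphi_a$.
Each $\varphi_a$ has multiplicity $d$ on $V_\ell$, so
$\Delta_k=P_1^{d(d+1)/2}P_2^{d^2}$.
Up to units, the discriminant of $R_\ell=\ZZ_\ell[\varphi]$ is $P_1P_2^2$.
The discriminant of $\ZZ_\ell[\beta]$ is $P_2$, by the identity
\[ (\varphi_a+\bar\varphi_a)-(\varphi_{a'}+\bar\varphi_{a'})
 =\varphi_a^{-1}(\varphi_a-\varphi_{a'})(\varphi_a-\bar\varphi_{a'}). \]
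Denote the eigenspaces of complex conjugation by the signs $\pm$,
so that $R_\ell^+=\ZZ_\ell[\beta]$.
As $\cO_\ell$ is unramified, we obtain
\[ [\cO_\ell:R_\ell]=|P_1P_2^2|_\ell^{-1/2},\qquad
   [\cO_\ell^+:R_\ell^+]=|P_2|_\ell^{-1/2}, \]
and hence $[\cO_\ell^-:R_\ell^-]=|P_1P_2|_\ell^{-1/2}$.
Consequently
\[ [\fu(\cO_\ell):\fu(R_\ell)]
  =[\cO_\ell^-:R_\ell^-]^d\,[\cO_\ell:R_\ell]^{d(d-1)/2}
  =|\Delta_k|_\ell^{-1/2}. \]
\qed

\num{Proposition 2.5.} (Cf. \cite{ST}, \S 3, for the ordinary case.)
{\em Let $A_1,\dots,A_n$ be simple abelian varieties over $\FF$
with Newton polygons $\xi_1,\dots,\xi_n$.
Given $q_0$ and $\varepsilon>0$,
there are infinitely many powers $q$ of $q_0$ such that
\[ \#S(A_i,q)\geq q^{c(\xi_i)/2-\varepsilon}\qquad\text{for all } i. \]}

\pf
If $A_i$ is supersingular, then $c(\xi_i)=0$
and every point of $Z_{\xi_i}$ is isogenous to $A_i$.
It is then enough that $\FF_q$ contain a field of definition of one such point.
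We may thus replace $q_0$ by a power and assume
that all the $A_i$ are as in \S 2.2.
Choose $\Sigma$ and $k_0$ that work for all of them.

Consider the finitely many numbers $\alpha$ attached to the $A_i$,
as elements of one number field.
Choose $k_1\geq1$ such that
\[ |\alpha^{k_0k_1}-1|_v<|\alpha^{k_0}-1|_v \]
whenever $v$ is a place above $\Sigma$ at which $\alpha$ is a unit.
For $k\equiv k_0\pmod{k_0k_1}$ we then have
$|1-\alpha^k|_v=|1-\alpha^{k_0}|_v$ at these places.
At a finite place where $\alpha$ is not a unit,
we have $|1-\alpha^k|_v=\max(1,|\alpha|_v^k)$.
Along this progression each $\alpha^k$ is equidistributed on the unit circle.
So for a small $\eta>0$, infinitely many $k$ in the progression satisfy
$|1-\alpha^k|\geq\eta$ for all $\alpha$.
We keep only these $k$. The implied constants below do not depend on $k$.

Let $A$ be one of the $A_i$, with Newton polygon $\xi$.
The $p$-adic absolute values of the eigenvalues of
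$q_0^{-1}\operatorname{Sym}^2(\pi)$ are the numbers $q_0^{1-s_a-s_{a'}}$
with $a\leq a'$.
Therefore $|\Delta_k|_p\gg q^{c(\xi)}$.
We also have $|\Delta_k|\gg1$,
and $|\Delta_k|_\ell\gg1$ for the other $\ell\in\Sigma$.
By the product formula, the positive integer
$B=\prod_{\ell\notin\Sigma}|\Delta_k|_\ell^{-1}$ satisfies $B\gg q^{c(\xi)}$.
Apply Lemma 2.4 at the $\omega(B)$ primes dividing $B$.
Since $C^{\omega(B)}=B^{o(1)}$, Lemma 2.3 gives
\[ \#S(A,q)\gg C^{-\omega(B)}B^{1/2}\gg q^{c(\xi)/2-\varepsilon/2}. \]
\qed

\begin{center}
{\large {\bf II. Constructions}}
\end{center}

\begin{center}
{\large 3. Linear systems with common coefficients}
\end{center}

\num{3.1.}
Fix integers $0\leq r_i<n_i$ for $1\leq i\leq t$.
Put $n=\max n_i$ and $r=\max r_i$, and assume $r\geq1$.
For $a=(a_1,\dots,a_{n+r-1})$ and $b=(b_1,\dots,b_r)$,
let $\Pi_i(a,b)\subset\Aff^{n_i}$ be defined by
\begin{equation*}
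\sum_{v=1}^{n_i}a_{u+v-1}\,x_v=b_u\qquad(1\leq u\leq r_i).
\tag{3.1.1}
\end{equation*}
Let $H_i(a)$ be the $r_i\times n_i$ matrix of this system.
Let $\Omega$ be the open set of pairs $(a,b)$
for which every $H_i(a)$ has rank $r_i$.
We define
\[ W\subset\Aff^{n_1}\times\cdots\times\Aff^{n_t} \]
to be the Zariski closure of the union of the products
$\Pi_1(a,b)\times\cdots\times\Pi_t(a,b)$ for $(a,b)\in\Omega(\FF)$.
Each product has dimension $\sum(n_i-r_i)$,
and it is unchanged when $(a,b)$ is multiplied by a nonzero scalar.
Hence
\begin{equation*}
\dim W\leq\sum_{i=1}^t(n_i-r_i)+n+2r-2.
\tag{3.1.2}
\end{equation*}
The variety $W$ is defined over $\FF_p$,
and it depends only on the $n_i$ and $r_i$.

\num{Proposition 3.2.}
{\em Let $q>2t$, and let $S_i\subset\FF_q^{n_i}$ be subsets with
$\#S_i\geq 2t\,q^{r_i}$.
Then there is $(a,b)\in\Omega(\FF_q)$ such that
$\Pi_i(a,b)$ meets $S_i$ for every $i$.
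In particular $S_1\times\cdots\times S_t$ meets $W$.}

\medskip
\pf
Choose $(a,b)$ uniformly at random with coordinates in $\FF_q$, and fix $i$.
Let $z\in\FF_q^{n_i}$ be nonzero, with last nonzero entry $z_v$.
The $u$-th entry of $H_i(a)z$ is $z_va_{u+v-1}$
plus a linear form in the earlier coordinates of $a$.
So $a\mapsto H_i(a)z$ is surjective,
and $H_i(a)z$ is uniformly distributed in $\FF_q^{r_i}$.

As $b$ is uniform and independent of $a$,
the events $x\in\Pi_i(a,b)$ for $x\in S_i$ have probability $q^{-r_i}$.
Taking $z=x-x'$, we see that they are pairwise independent.
The number of points of $S_i\cap\Pi_i(a,b)$ thus has mean
$\mu=q^{-r_i}\#S_i$ and variance at most $\mu$.
By Chebyshev's inequality it is zero with probability at most
$1/\mu\leq1/(2t)$.

In the same way, $yH_i(a)$ is uniformly distributed in $\FF_q^{n_i}$
for every nonzero row vector $y\in\FF_q^{r_i}$.
So $H_i(a)$ has rank less than $r_i$ with probability at most
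$q^{r_i-n_i}\leq1/q<1/(2t)$.
The sum of these $2t$ probabilities is less than $1$.
\qed

\begin{center}
{\large 4. Subvarieties meeting every isogeny class}
\end{center}

\noindent{\bf A.} Elliptic curves.

\num{Theorem 4.1.}
{\em {\rm a)} Let $E_1,\dots,E_{2t}$ be ordinary elliptic curves over $\FF$.
There are elliptic curves $E_i'$ isogenous to $E_i$ such that the $t$ points
\[ \big(j(E'_{2i-1}),\,j(E'_{2i})\big)\in\Aff^2(\FF) \]
lie on a line.

{\rm b)} For every $n$, there is a subvariety of $\cA_1^n$ over $\FF_p$
of dimension at most $\lceil n/2\rceil+2$ that meets every isogeny class.
For $n\geq6$ it is different from $\cA_1^n$.}

\medskip
\pf
a) By Proposition 1.3, there is $q>2t$ such that, for each $i$, the set
$J_i\subset\FF_q$ of $j$-invariants of curves isogenous to $E_i$
has at least $\sqrt{2tq}$ elements.
Apply Proposition 3.2 with $n_i=2$, $r_i=1$ and $S_i=J_{2i-1}\times J_{2i}$.

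b) For a subset $I\subset\{1,\dots,n\}$, put $t=\lfloor\#I/2\rfloor$
and choose $t$ disjoint pairs in $I$.
Let $X_I$ be the locus where the coordinates outside $I$ are supersingular
and the $t$ points of the plane given by the pairs are collinear.
Collinear $t$-tuples form a variety of dimension at most $t+2$,
so $\dim X_I\leq\lceil\#I/2\rceil+2$.
By a), the variety $X_I$ meets every isogeny class
whose ordinary coordinates are exactly those in $I$.
Take the union of the $X_I$.
\qed

\num{Remark 4.2.}
For $n=6$, the hypersurface
\[ \det\begin{pmatrix}1&j_1&j_2\\1&j_3&j_4\\1&j_5&j_6\end{pmatrix}=0 \]
meets every ordinary isogeny class, for every $p$.
The large constant $C$ of Proposition 1.3 is essential to the proof.
If $q$ is a square, then three suitable translates of $\FF_{\sqrt q}^2$
in $\FF_q^2$ need not have a common transversal,
so that sets of size $\sqrt q$ give no margin in Proposition 3.2.

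\bigskip
\noindent{\bf B.} Abelian varieties of arbitrary dimension.

\num{4.3.}
Let $\cS=\cA_{g_1}\times\cdots\times\cA_{g_m}$,
let $M=\dim\cS$, and let $D=\max\dim\cA_{g_i}$.
Divide each leaf $Z_\xi$ into finitely many affine locally closed pieces.
By Noether normalization, each piece has a finite morphism to $\Aff^{c(\xi)}$.
Together these give a map
\[ \theta_\xi:Z_\xi(\FF)\to\Aff^{c(\xi)}(\FF) \]
whose fibers have bounded cardinality.
Only finitely many $\xi$ occur in dimension at most $\max g_i$.
We fix a field $\FF_{q_0}$ over which all their pieces and morphisms are defined.

Write each coordinate of a point $x\in\cS(\FF)$, up to isogeny,
as a product of simple abelian varieties.
The {\em type} $\tau$ of $x$ records, for each coordinate,
the list of the Newton polygons of these simple factors.
There are finitely many types.
Let $Z_\tau$ be the product of the leaves $Z_\xi$ over all the simple factors.
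Its dimension $N=\sum c(\xi)$ is at most $M$.
The $\theta_\xi$ give a map $\theta_\tau$ from $Z_\tau$ to $\Aff^N$.
Taking products of polarized abelian varieties gives a morphism
$\mu_\tau:Z_\tau\to\cS\otimes\FF$.

For a subvariety $W\subset\Aff^N$, let $X(\tau,W)$ be the closure of
$\mu_\tau(\theta_\tau^{-1}W)$.
Then
\begin{equation*}
\dim X(\tau,W)\leq\dim W.
\tag{4.3.1}
\end{equation*}
Let $x$ have type $\tau$, with simple factors $A_j$ and Newton polygons $\xi_j$.
Given $\varepsilon>0$, Proposition 2.5 provides arbitrarily large powers $q$
of $q_0$ for which the sets
$Q_j=\theta_{\xi_j}(S(A_j,q))\subset\FF_q^{c(\xi_j)}$ satisfy
\begin{equation*}
\#Q_j\geq q^{c(\xi_j)/2-\varepsilon}\qquad\text{for all } j.
\tag{4.3.2}
\end{equation*}
If $\prod Q_j$ meets $W$, then $X(\tau,W)$ contains a point isogenous to $x$.

\num{Theorem 4.4.}
{\em {\rm a)} There is a subvariety $X\subset\cS$ over $\FF_p$
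that meets every isogeny class of $\cS(\FF)$ and satisfies
\[ \dim X\leq\tfrac12M+3\sqrt M+2D. \]
In particular, for $\cS=\cA_g^m$ we have
$\dim X\leq\frac12\dim\cS+O_g(\sqrt m)$.

{\rm b)} Suppose that the factors of $\cS$ can be divided into four groups,
each of total dimension at least $3$.
This holds if four of the $g_i$ are at least $2$.
Then there is a hypersurface in $\cS$ that meets every isogeny class
of $\cS(\FF)$.}

\medskip
\pf
For each type $\tau$ we shall find a subvariety $W_\tau\subset\Aff^N$,
depending only on $\tau$,
that meets $\prod Q_j$ whenever (4.3.2) holds with $\varepsilon$ small
and $q$ large.
The union $X$ of the $X(\tau,W_\tau)$ and of their conjugates over $\FF_p$
then meets every isogeny class.
By (4.3.1), it suffices to bound $\dim W_\tau$.
We ignore the factors with $c(\xi_j)=0$, for which $Q_j$ is a point,
and we may assume $N\geq1$.

a) Go through the simple factors in any order and collect them into blocks,
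closing a block as soon as the sum of its $c(\xi_j)$ reaches $\sqrt N$.
The last block may fall short of this bound.
We obtain $t\leq\sqrt N+1$ blocks, and their sums $n_i$ satisfy
$1\leq n_i<\sqrt N+D$.
Put $r_i=\lceil n_i/2\rceil-1$.
Then
\[ r_i\leq\frac{n_i-1}{2},\qquad \sum_i(n_i-r_i)\leq\frac N2+t. \]
If all $r_i$ vanish, take $W_\tau=\Aff^N$; in this case $N\leq N/2+t$.
Otherwise let $W_\tau$ be the variety of \S 3.1.
By (3.1.2), in both cases
\[ \dim W_\tau\leq\frac N2+3\sqrt N+2D\leq\frac M2+3\sqrt M+2D. \]
Let $S_i\subset\FF_q^{n_i}$ be the product of the $Q_j$ in the $i$-th block.
With $\varepsilon=1/(4N)$, the inequalities (4.3.2) give
\[ \#S_i\geq q^{n_i/2-1/4}\geq q^{1/4}q^{r_i}. \]
So Proposition 3.2 applies when $q$ is large.

b) We need $\dim W_\tau<M$.
If $N<M$, take $W_\tau=\Aff^N$.
If $N=M$, then the four groups give a decomposition
$\Aff^N=\prod_{i=1}^4\Aff^{m_i}$, where $m_i\geq3$
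is the dimension of the $i$-th group.
Let $S_i'\subset\FF_q^{m_i}$ be the product of the corresponding $Q_j$.
With $\varepsilon=1/(4N)$ we have $\#S_i'\geq q^{m_i/2-1/4}$.

Consider the $m_i$ projections of $\Aff^{m_i}$
to three cyclically consecutive coordinates.
Each coordinate occurs in three of them.
By Shearer's inequality (\cite{CGFS}),
the product of the cardinalities of the $m_i$ images of $S_i'$
is at least $(\#S_i')^3$.
Hence one of these images $S_i\subset\FF_q^3$ satisfies
\[ \#S_i\geq(\#S_i')^{3/m_i}\geq q^{5/4}. \]
Let $W\subset(\Aff^3)^4$ be the variety of \S 3.1
for $t=4$, $n_i=3$ and $r_i=1$.
It consists of the coplanar quadruples, and $\dim W\leq11$.
By Proposition 3.2 it meets $S_1\times\cdots\times S_4$ when $q$ is large.
Let $W_\tau$ be the union of the preimages of $W$
under all the choices of the four projections.
Then $\dim W_\tau\leq M-1$, and $W_\tau$ meets $\prod Q_j$.
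Finally, since $\cS$ is irreducible and quasi-projective,
the resulting variety $X$ lies in a hypersurface.
\qed

\num{Proposition 4.5.}
{\em Consider the subvarieties $X\subset\cA_1^n$ over $\FF_p$
with the following property:
among the $n$-tuples of $\FF_q$-isogeny classes of elliptic curves over $\FF_q$,
the proportion represented by curves whose $j$-invariants give a point of $X$
tends to $1$ as $q\to\infty$.
The least dimension of such an $X$ lies between $n/2$ and $n/2+3\sqrt n+2$.}

\medskip
\pf
An $\FF_q$-isogeny class is determined by its Frobenius trace $a$,
and $|a|\leq2\sqrt q$.
Every such integer $a$ prime to $p$ occurs,
and there are at most five supersingular classes (\cite{Wat}, Theorem 4.1).
So the number of classes has order of magnitude $\sqrt q$.
Each $j$-invariant belongs to a bounded number of classes.
The property therefore forces $\#X(\FF_q)\gg q^{n/2}$,
and hence $\dim X\geq n/2$.

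Conversely, fix $\eta>0$.
All but $o(\sqrt q)$ of the classes are ordinary with $4q-a^2\geq q^{1-\eta}$.
By Lemma 1.2 with $k=1$ and Siegel's bound $h_K\gg_\eta|d_K|^{1/2-\eta}$,
such a class contains $\gg_\eta(4q-a^2)^{1/2-\eta}$ distinct $j$-invariants.
For $\eta$ small and $q$ large, this is at least $q^{1/2-1/(4n)}$.
Let $X\subset\Aff^n$ be the variety $W_\tau$ in the proof of Theorem 4.4 a),
for $n$ ordinary factors of dimension one.
That proof shows that $X$ meets the product of any $n$ subsets of $\FF_q$
of this size, and that $\dim X\leq n/2+3\sqrt n+2$.
\qed

\num{Remark 4.6.}
For isogenies over $\FF$, we do not prove that dimension $M/2$ is necessary.
Our varieties are also special ones,
so the results say nothing about a subvariety given in advance,
such as the Torelli locus.
The construction needs several factors that move independently
in their isogeny classes, and for this reason it does not apply
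to $\cA_g$ itself.

\begin{thebibliography}{CGFS}

\bibitem[Al]{Alon}
N. Alon, Eigenvalues, geometric expanders, sorting in rounds,
and Ramsey theory. {\em Combinatorica} 6 (1986), 207--219.

\bibitem[CW]{CW}
J. L. Carter and M. N. Wegman, Universal classes of hash functions.
{\em J. Comput. System Sci.} 18 (1979), 143--154.

\bibitem[CO]{CO}
C.-L. Chai and F. Oort, Abelian varieties isogenous to a Jacobian.
{\em Ann. of Math.} 176 (2012), 589--635.

\bibitem[CGFS]{CGFS}
F. R. K. Chung, R. L. Graham, P. Frankl and J. B. Shearer,
Some intersection theorems for ordered sets and graphs.
{\em J. Combin. Theory Ser. A} 43 (1986), 23--37.

\bibitem[De]{Del}
P. Deligne, Vari\'et\'es ab\'eliennes ordinaires sur un corps fini.
{\em Invent. Math.} 8 (1969), 238--243.

\bibitem[Ha]{Ham}
P. Hamacher, The geometry of Newton strata in the reduction modulo $p$
of Shimura varieties of PEL type.
{\em Duke Math. J.} 164 (2015), 2809--2895.

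\bibitem[ILL]{ILL}
R. Impagliazzo, L. A. Levin and M. Luby,
Pseudo-random generation from one-way functions.
{\em Proc. 21st ACM Symposium on Theory of Computing} (1989), 12--24.

\bibitem[MZ]{MZ}
D. Masser and U. Zannier, Abelian varieties isogenous to no Jacobian.
{\em Ann. of Math.} 191 (2020), 635--674.

\bibitem[O1]{O1}
F. Oort, Foliations in moduli spaces of abelian varieties.
{\em J. Amer. Math. Soc.} 17 (2004), 267--296.

\bibitem[O2]{O2}
F. Oort, Foliations in moduli spaces of abelian varieties
and dimension of leaves.
In {\em Algebra, arithmetic, and geometry, Vol. II},
Progr. Math. 270, Birkh\"auser, 2009, 465--501.

\bibitem[ST]{ST}
A. N. Shankar and J. Tsimerman,
Unlikely intersections in finite characteristic.
{\em Forum Math. Sigma} 6 (2018), e13.

\bibitem[Ta]{Tate}
J. Tate, Endomorphisms of abelian varieties over finite fields.
{\em Invent. Math.} 2 (1966), 134--144.

\bibitem[Ts]{Ts}
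J. Tsimerman, The existence of an abelian variety over $\bar{\QQ}$
isogenous to no Jacobian.
{\em Ann. of Math.} 176 (2012), 637--650.

\bibitem[Wa]{Wat}
W. C. Waterhouse, Abelian varieties over finite fields.
{\em Ann. Sci. \'Ecole Norm. Sup.} (4) 2 (1969), 521--560.

\end{thebibliography}

\end{document}
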